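\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\p{\partial}
\def\ve{\varepsilon}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fh{\mathfrak h}\def\fq{\mathfrak q}
\def\ip{{\mathsf p}}\def\jf{{\mathsf f}}
\newcommand{\w}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Global solutions of the 3D Euler--Maxwell system for electrons with small unweighted Sobolev data}
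\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Euler--Maxwell system for electrons in $\R^3$ is known to have global smooth solutions near the constant equilibrium if the perturbation is small, has no generalized vorticity, and decays fast enough at infinity. We remove the decay assumption. For every smooth pressure law with sound speed below the speed of light, smallness in an unweighted space $H^N$ implies global existence, uniform $H^N$ bounds and scattering. The system is a quasilinear Klein--Gordon system with two speeds and has space-time resonances, so no normal form makes it cubic. The quasilinear terms are handled by a good unknown, a quartic energy estimate and the $L^2_tL^\infty_x$ Strichartz norm. The resonant terms are handled by a trilinear restriction estimate, together with a quadrilinear estimate at the space-time resonances.
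\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem for the Euler--Maxwell system for electrons
\begin{equation}\label{EM}
\left\{\begin{aligned}
&\p_tn+\dv((1+n)v)=0,\qquad (t,x)\in[0,\infty)\times\R^3,\\
&\p_tv+v\cdot\nabla v+\nabla\fh(n)+E+v\times B=0,\\
&\p_tB+\curl E=0,\qquad \p_tE-\curl B=(1+n)v,\\
&(n,v,E,B)(0)=(n_0,v_0,E_0,B_0).
\end{aligned}\right.
\end{equation}
Here $1+n$ and $v$ are the density and velocity of the electrons, and $(E,B)$ is the electromagnetic field. The enthalpy $\fh$ is smooth near $0$, with $\fh(0)=0$ and $\fh'(0)=c^2$, where $0<c<1$ is the ratio of the speeds of sound and light. As usual we impose the conditions
\begin{equation}\label{constraint}
\dv E=-n,\qquad B=\curl v,
\end{equation}
which are propagated by the flow. We prove the following theorem.

\begin{theorem}\label{thm}
There is an integer $N_0$ with the following property. For every integer $N\ge N_0$ there is $\ve_0=\ve_0(N,\fh)>0$ such that, if the data satisfy \eqref{constraint} and
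\[
\ve:=\|(n_0,v_0,E_0,B_0)\|_{H^N(\R^3)}\le\ve_0,
\]
then \eqref{EM} has a unique solution in $C([0,\infty),H^N)$, and
\[
\|(n,v,E,B)\|_{L^\infty([0,\infty),H^N)}+\|(n,v,E,B)\|_{L^2([0,\infty),W^{1,\infty})}\ls\ve .
\]
Moreover, there is an $H^N$ solution of the linearized system whose difference from $(n,v,E,B)(t)$ tends to zero in $H^s$ as $t\to\infty$, for every $s<N$.
\end{theorem}

\begin{remark}
Theorem \ref{thm} extends the global results of Germain--Masmoudi \cite{GM} and Ionescu--Pausader \cite{IP} by dropping their weighted norms. No symmetry, angular regularity, $L^p$ bound with $p<2$ or negative Sobolev norm is put in their place. For example, the data may be a sum of small bumps at arbitrary distances from one another. We know of no earlier global result in unweighted Sobolev spaces for a three-dimensional quasilinear system with space-time resonances at nonzero frequencies.
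\end{remark}

\begin{remark}
The integer $N_0$ does not depend on $\fh$. It is large and we have not computed it. The theorem does not cover flows with $B\ne\curl v$, nor the two-fluid system.
\end{remark}

Earlier work falls into three groups.

\smallskip
$\bullet$ The case of localized data

\smallskip
Guo \cite{Guo} constructed global irrotational solutions of the Euler--Poisson system for electrons, using the normal form of Shatah \cite{Sh}. For \eqref{EM}, global existence was proved in \cite{GM} under a generic condition on $c$, and in \cite{IP} without it. General Klein--Gordon systems with several speeds are treated in \cite{De}, the planar version of \eqref{EM} in \cite{DIP}, and the two-fluid system in \cite{GIP}. These proofs integrate by parts in frequency and need weighted norms of the data.

\smallskip
$\bullet$ The case of unweighted data without quadratic resonances

\smallskip
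Improving on Delort--Fang \cite{DF}, Hou and Yin \cite{HY} proved global existence for quasilinear Klein--Gordon equations with small $H^N$ data in dimensions at least three. Zheng \cite{Zh} had used a similar scheme to obtain almost global three-dimensional gravity water waves, and Ifrim--Pineau--Tataru \cite{IPT} have recently obtained global ones. For cubic quasilinear Schr\"odinger and wave equations see \cite{IT,GLY}.

\smallskip
$\bullet$ The case of unweighted data with quadratic resonances

\smallskip
The three-dimensional scattering results known to us are semilinear and assume radial symmetry or angular regularity. See \cite{GN} for the Zakharov system, \cite{CH} for the resonant Dirac--Klein--Gordon system and \cite{BC} for the Klein--Gordon--Schr\"odinger system.

\smallskip
Let us explain the proof. Our starting point is the idea of \cite{HY,Zh}. A good unknown and a normal form in the energy give an inequality of the form
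\begin{equation}\label{quartic}
\|U(t)\|_{H^N}^2\ls\|U(0)\|_{H^N}^2+\int_0^t\|U\|_{W^{N',\infty}}^2\|U\|_{H^N}^2\,ds,
\end{equation}
and the $L^2_tL^\infty_x$ norm is controlled by Strichartz estimates, which need no decay. For \eqref{EM} both steps meet an obstacle: an electromagnetic wave can decay resonantly into two slower waves. However, the interactions that lose derivatives are not resonant. We apply the scheme \eqref{quartic} to those, and estimate the remaining ones directly in spaces of bounded $p$-variation.

The three space-time normals of a resonant interaction are linearly independent unless the frequencies are collinear. We therefore decompose by angle, as in the local theory of the Zakharov system \cite{BH}. At each angle we use a trilinear restriction estimate in $L^p$ with $p<1$. This leaves room to pass to variation norms, much as bilinear restriction does in \cite{CH}. Every dyadic angle contributes the same bound. We sum them by showing that a wave can concentrate at only a few angles and scales.

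At a space-time resonance the two slower waves travel together. The sum over modulations then has no decay, and we cannot place the fast wave in a Strichartz-admissible variation space. We split off an explicit normal form term $\cB$ and estimate its effect on the slower waves as a quadrilinear form, by integrating along the rays of the fast wave.

Section 2 contains the resonance analysis and the function spaces. The multilinear estimates are proved in Section 3 and the higher order energy estimate in Section 4. Section 5 closes the argument. The restriction estimate is proved in Appendix A.

\section{Preliminaries}

Implicit constants may depend on $\fh$ and $N$. Exponents denoted by $C$ are absolute. We write $P_k$, $k\ge0$, for the inhomogeneous Littlewood--Paley projections, $\tilde P_k=\sum_{|j-k|\le3}P_j$, and $P_\Omega$ for the sharp Fourier projection to a set $\Omega$. A norm $\|f\|$ without subscript is an $L^2$ norm.

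\subsection{Diagonalization and resonance analysis}

Let $\mathbb P$ be the Leray projection, $v_T=\mathbb Pv$, $v_L=v-v_T$, and similarly for $E$. Put
\[
\Lambda_b=\sqrt{1-\Delta},\quad\Lambda_e=\sqrt{1-c^2\Delta},\quad
U_b=\Lambda_bv_T-iE_T,\quad U_e=v_L-i\Lambda_eE_L,\quad U=(U_b,U_e).
\]
By \eqref{constraint}, $v\cdot\nabla v+v\times B=\nabla|v|^2/2$ and $\|U\|_{H^N}\sim\|(n,v,E,B)\|_{H^N}$. The system becomes
\begin{equation}\label{diag}
\begin{aligned}
(\p_t+i\Lambda_b)U_b&=\cN_b:=-i\mathbb P(nv),\\
(\p_t+i\Lambda_e)U_e&=\cN_e:=-\nabla\big(\tfrac12|v|^2+\fh(n)-c^2n\big)-i\Lambda_e(1-\mathbb P)(nv),\\
v&=\Lambda_b^{-1}\Re U_b+\Re U_e,\qquad n=\Lambda_e^{-1}\dv\Im U_e .
\end{aligned}
\end{equation}

Let $\Lambda_j=(1+c_j^2|\xi|^2)^{1/2}$, $j=1,2,3$, be of type $b$ or $e$. For $\xi_3=\xi_1+\xi_2$ set
\[
\Phi=\Lambda_3(\xi_3)-\Lambda_1(\xi_1)-\Lambda_2(\xi_2),\quad g_j=\nabla\Lambda_j(\xi_j),\quad
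\lambda=\max_j\w{\xi_j},\quad\mu=\min_j\w{\xi_j}.
\]
The triple of types is called \emph{resonant} if $\Lambda_3=\Lambda_b$ and at least one of $\Lambda_1,\Lambda_2$ is $\Lambda_e$. Let $\eta_*=\frac12\min\{1,c^{-2}-1\}$.

\begin{lemma}\label{lem:res}
{\rm(i)} For a nonresonant triple, $|\Phi|\gs\mu^{-1}$.

{\rm(ii)} For a resonant triple, let $|\Phi|\le\eta_*$ and $\w{\xi_2}\ls\w{\xi_1}$. Then $|\xi_1|\sim|\xi_3|\sim\lambda$, $\w{\xi_2}\sim\mu$, and
\begin{equation}\label{vel}
|g_3|-|g_1|\gs\lambda^{-3},\qquad|g_3|-|g_2|\gs\mu^{-3},\qquad|g_3-g_1|\ls\mu/\lambda .
\end{equation}
If $\lambda$ is large, then also
\begin{equation}\label{vel2}
|g_1-g_2|\gs\mu^{-3}.
\end{equation}

{\rm(iii)} The set $\Sigma=\{\Phi=0,\ g_1=g_2\}$ is compact. On it $\xi_1,\xi_2\neq0$ and $(1-c^2)|\xi_3|^2\ge3$, whereas $(1-c^2)|\xi_j|^2\le c^2$ if $j\le2$ and $\Lambda_j=\Lambda_b$.
\end{lemma}
\begin{proof}
(i) Here $\Lambda_1,\Lambda_2\ge\Lambda_3$. If $|\xi_3|$ is the smallest of the three lengths, then $-\Phi\ge1$. If $|\xi_j|$ is the smallest and $j\le2$, then $-\Phi\ge\Lambda_3(\xi_j)-c_3|\xi_j|\gs\mu^{-1}$.

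(ii) We have $\Lambda_3\ge\Lambda_j+1/2$ for $j=1,2$, and $|g_j|^2=c_j^2(1-\Lambda_j^{-2})$. This gives the sizes of the frequencies and $|g_3|-|g_j|\gs\lambda^{-3}$, hence \eqref{vel} when $\lambda\ls\mu$. Now let $\lambda$ be large, and use
\[
|\xi_1+\xi_2|\le c_1|\xi_1|+c_2|\xi_2|+3 .
\]
If $c_1=c_2=c$, this forces $|\xi_1|\sim|\xi_2|\sim|\xi_1-\xi_2|\sim\lambda$, and \eqref{vel2} follows from $\nabla^2\Lambda_e\gs\lambda^{-3}$. Otherwise it forces the wave of type $b$ among the first two to have frequency $\sim\lambda$. Its speed is then close to $1$, as is $|g_3|$, while the other speed is below $c$. This gives \eqref{vel2}. It also gives \eqref{vel} for $\lambda\gg\mu$, because then $\Lambda_1=\Lambda_3$ and $\Lambda_2=\Lambda_e$.

(iii) Compactness follows from \eqref{vel2}. If one of $\xi_1,\xi_2$ vanishes on $\Sigma$, both do, and then $\Phi=-1$. The vectors $(\Lambda_j,c\xi_j)$, $j=1,2$, have Minkowski length at least $1$. Their sum has length at least $2$, so $1+(1-c^2)|\xi_3|^2\ge4$. The last assertion follows from $|g_1|=|g_2|<c$.
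\end{proof}

For each resonant triple, cover a neighbourhood of $\Sigma$ by finitely many disjoint products $\fc_1\times\fc_2$ of small dyadic cubes. We call them \emph{singular pairs}. We may assume that $|\Phi|\le\eta_*$ and $|\xi_j|\sim1$ on them. By (iii) there is a compact annulus $\cF\not\ni0$ such that, for all singular pairs,
\begin{equation}\label{sep}
\fc_1+\fc_2\subset\cF,\qquad \fc_j\cap\cF=\emptyset\quad\text{if }\Lambda_j=\Lambda_b,\ j=1,2 .
\end{equation}
By compactness there is $\eta_0\le\eta_*/2$ such that \eqref{vel2} holds whenever $|\Phi|\le2\eta_0$ outside the singular pairs.

\subsection{Function spaces and Strichartz estimates}

Fix $\Lambda\in\{\Lambda_b,\Lambda_e\}$ and put $L=\p_t+i\Lambda$. A \emph{step wave} is a finite sum
\[
u=\sum_k\mathbf 1_{J_k}(t)e^{-it\Lambda}f_k,\qquad |u|_p:=\Big(\sum_k\|f_k\|^p\Big)^{1/p},
\]
with disjoint, possibly unbounded, intervals $J_k$. It is an \emph{$M$-wave} if it has at most $M$ terms and $\|f_k\|\le1$ for all $k$. The space $\cU^2$ is the atomic space generated by step waves with $|u|_2\le1$. The norm of $\cV^p$ is the supremum plus the $p$-variation of the right-continuous function $e^{it\Lambda}u(t)\in L^2$. Bounded Fourier multipliers and cutoffs to time intervals act boundedly on these spaces. We use the following standard facts \cite[Section 2]{HHK}.

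\smallskip
(F1) $\cV^\rho\subset\cU^2\subset\cV^2\subset\cV^r$ for $\rho<2<r$. An element of the unit ball of $\cV^p$ is a sum $\sum_{m\ge0}C2^{-m}u^m$ of $C2^{pm}$-waves $u^m$. Hence a bound $M^\beta$ on $M$-waves extends to $\cV^p$ if $\beta<1/p$.

\smallskip
(F2) For $F\in L^1L^2$, the function $\int_0^te^{-i(t-s)\Lambda}F\,ds$ has norm in $\cU^2$, respectively $\cV^{p}$, bounded by $C\sup|\iint F\bar w|$ over the unit ball of $\cV^2$, respectively $\cV^{p'}$.

\smallskip
(F3) Let $Q_{<h}$ be a smooth even cutoff to modulations $|\tau+\Lambda(\xi)|\le h$, and $Q_{\ge h}=1-Q_{<h}$. For a step wave $u$, the function $Q_{<h}u$ is an average, with bounded total weight, of step waves with the same $f_k$ and shifted intervals. Moreover
\[
\|Q_{\ge h}u\|_{L^pL^2}\ls h^{-1/p}|u|_p\quad(1\le p<\infty),\qquad \|Q_{\ge h}u\|_{L^2L^2}\ls h^{-1/2}\|u\|_{\cV^2}.
\]

Given a unit vector $\omega$, write $\xi=s\omega+\xi^\perp$ with $\xi^\perp\perp\omega$.

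\begin{lemma}\label{lem:str}
Let $u=e^{-it\Lambda}f$ and $u_j=e^{-it\Lambda_j}f_j$. Then
\begin{gather}
\|P_ku\|_{L^qL^p}\ls2^{Ck}\|f\|,\qquad(q,p)=(2,8),\ (8/3,4),\ (4,3),\label{str}\\
\|u\|_{L^4_{t,x}}\ls\mu^C(\lambda d)^{1/4}\|f\|\quad\text{if }|s-s_0|\le d,\ |\xi^\perp|\ls\mu,\ \w\xi\ls\lambda\text{ on }\operatorname{supp}\hat f,\label{L4}\\
\|u_1u_2\|_{L^2_{t,x}}^2\ls\|f_1\|^2\|f_2\|^2\sup_{\tau,\zeta}\int\delta\big(\tau-\Lambda_1(\xi)-\Lambda_2(\zeta-\xi)\big)\,d\xi,\label{bil}
\end{gather}
where the last integral is over $\xi\in\operatorname{supp}\hat f_1$, $\zeta-\xi\in\operatorname{supp}\hat f_2$.
\end{lemma}
\begin{proof}
The bounds \eqref{str} follow by $TT^*$ from the decay rate $|t|^{-3/2}$. For \eqref{L4}, use Bernstein's inequality and Plancherel's theorem in $x\cdot\omega$, and then Minkowski's inequality. For each $s$ apply the planar Strichartz estimate $\|e^{it\sqrt{m^2-\Delta}}\phi\|_{L^4}\ls m^{1/4}\|\w{\nabla/m}^{1/2}\phi\|$, with $1\ls m\ls\lambda$. Finally \eqref{bil} follows from Plancherel's theorem and the Cauchy--Schwarz inequality.
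\end{proof}

All three estimates hold for step waves with $|u|_2$ in place of $\|f\|$. In \eqref{str} and \eqref{L4} one may even use $|u|_q$ and $|u|_4$.

\section{Multilinear estimates}

In this section $u_j$ is scalar and of type $\Lambda_j$, and $\w{F,u}=\iint F\bar u\,dxdt$. In each product $u_1u_2$ one factor vanishes outside a bounded time interval. No constant depends on that interval. For a resonant triple let $\Pi(u_1,u_2)=\sum P_{\fc_1}u_1P_{\fc_2}u_2$, summed over the singular pairs. For other triples let $\Pi=0$.

\begin{proposition}\label{prop:tri}
There is $r>2$ such that the following holds.

{\rm(a)} If $u_j$ has frequency $2^{k_j}$, $\lambda=2^{\max k_j}$ and $\mu=2^{\min k_j}$, then
\begin{equation}\label{tri}
|\w{u_1u_2-\Pi(u_1,u_2),u_3}|+\Big|\iint u_1u_2u_3\Big|\ls\mu^C\lambda^{9/10}\prod_j\|u_j\|_{\cV^r}.
\end{equation}

{\rm(b)} For each singular pair there is a decomposition $P_{\fc_1}u_1P_{\fc_2}u_2=\sum_\kappa(G_\kappa+H_\kappa)$, bilinear in $(u_1,u_2)$, with
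\begin{align}
\sum_\kappa|\w{G_\kappa,u_3}|&\ls\|u_1\|_{\cV^2}\|u_2\|_{\cV^2}\|u_3\|_{\cV^r},\label{G}\\
\sum_\kappa|\w{H_\kappa,u_3}|&\ls\|u_1\|_{\cV^2}\|u_2\|_{\cV^2}\|u_3\|_{\cV^{r'}}.\label{H}
\end{align}
\end{proposition}

Each $H_\kappa$ has modulation bounded away from zero, so $L^{-1}H_\kappa$ is defined by a space-time multiplier. Here $L=\p_t+i\Lambda_b$.

\begin{proposition}\label{prop:quad}
Let $H'_{\kappa'}$ be formed from $u_1',u_2'$ and any singular pair, and let $m$ be smooth near $\cF$. Then
\begin{align}
\sum_\kappa\|L^{-1}H_\kappa\|_{L^2L^8}&\ls\|u_1\|_{\cU^2}\|u_2\|_{\cU^2},\label{Hstr}\\
\sum_{\kappa,\kappa'}|\w{H_\kappa,m(D)L^{-1}H'_{\kappa'}}|&\ls\|u_1\|_{\cV^2}\|u_2\|_{\cV^2}\|u_1'\|_{\cV^2}\|u_2'\|_{\cV^2}.\label{HH}
\end{align}
\end{proposition}

\subsection{Frequency decompositions}\label{ss:dec}

\noindent\textbf{Modulations.} If $|\Phi|\ge d$ on the supports, then $\w{Q_{<d/4}u_1Q_{<d/4}u_2,Q_{<d/4}u_3}=0$. So $\w{u_1u_2,u_3}$ is a sum of three terms, the $j$th of which contains $Q_{\ge d/4}u_j$. The third is absent if $u_3$ has modulation at most $d/4$. We call this the \emph{modulation splitting}. By (F3), the cutoffs $Q_{<d/4}$ on the other factors do not affect our estimates.

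\smallskip
\noindent\textbf{Cubes.} To prove \eqref{tri}, cut the frequencies into dyadic cubes of side a small multiple of $\mu^{-3}$, refining the singular pairs. It suffices to show that a nonsingular pair of cubes contributes at most
\begin{equation}\label{cube}
\mu^C\lambda^{5/6}(M_1M_2M_3)^{1/2-\nu}
\end{equation}
for $M_j$-waves, with some $\nu>0$. Indeed, (F1) then gives a bound in $\cV^{r_1}$ for all $r_1>2$ close to $2$. There are $O(\lambda^C)$ cubes, and each cube of the two highest frequency factors is used $O(\mu^C)$ times. An $M$-wave satisfies $\sum_\fc\|P_\fc u\|_{\cV^{r_1}}^{r_1}\ls M$. By H\"older's inequality the total is $O(\mu^C\lambda^{9/10}\prod M_j^{1/r_1})$, and \eqref{tri} follows for $r<r_1$.

Suppose that $|\Phi|\gs\mu^{-1}$ on the pair. In the modulation splitting, the norms $L^2_{t,x}\times L^4_{t,x}\times L^4_{t,x}$ give $\mu^C\lambda^{1/2}\prod M_j^{1/2}$. The norms $L^4L^2\times L^{8/3}L^4\times L^{8/3}L^4$ give $\lambda^C\prod M_j^{3/8}$. A geometric mean yields \eqref{cube}. The same argument applies to $\iint u_1u_2u_3$, whose phase is at least $3$.

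There remain the nonsingular pairs of resonant type with $|\Phi|\le2\eta_0$. We call them \emph{regular}. From now on fix a regular or singular pair, labelled so that $\w{\xi_2}\ls\w{\xi_1}$. The cubes are so small that \eqref{vel}, and for a regular pair \eqref{vel2}, hold for all $\xi_1\in\fc_1$, $\xi_2\in\fc_2$ and $\xi_3\in\fc_1+\fc_2$. For the first inequality in \eqref{vel}, note that the gradient of $|g_j|$ is $O(\w{\xi_j}^{-3})$.

\smallskip
\noindent\textbf{Angles.} Rotate so that $\fc_1$ is centred on the first axis. A \emph{cap} $\kappa$ is a proper dyadic subsquare of $[-\frac12,\frac12)^2$, viewed as a set of slopes $(\xi^2,\xi^3)/\xi^1$. Let $|\kappa|$ be its side, $\omega=\omega_\kappa$ its central direction and $\kappa^+$ its dyadic predecessor. With a large constant $C_1$ such that $C_1\lambda$ is a power of two, put
\begin{gather*}
\theta=C_1\lambda|\kappa|,\qquad T_\kappa=\{\xi\in\fc_2:|\xi^\perp|\le\theta\},\\
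\Omega_1=\{\xi\in\fc_1:\ \text{the slope of $\xi$ is in }\kappa\},\qquad\Omega_2=T_{\kappa^+}\setminus T_\kappa .
\end{gather*}
Then $T_\kappa\subset T_{\kappa^+}$, and the initial square has $T=\fc_2$. Hence the sets $\Omega_1\times\Omega_2$ partition $\fc_1\times\fc_2$ up to the null set $\xi_1\times\xi_2=0$. On a nonempty one,
\begin{equation}\label{angle}
|\xi_1^\perp|\ls\theta/C_1,\qquad\theta<|\xi_2^\perp|\le3\theta,\qquad|\xi_1\times\xi_2|\gs\lambda\theta,\qquad\theta\ls\mu .
\end{equation}
Let $I_\kappa=\w{P_{\Omega_1}u_1P_{\Omega_2}u_2,u_3}$.

\smallskip
\noindent\textbf{Longitudinal frequencies.} On $\Omega_1\times\Omega_2$ we have $\Phi=\varphi(s_1,s_2)+O(\theta^2)$, where $\varphi=\Phi(s_1\omega,s_2\omega)$. A dyadic square $S$ of side $d$ in the $(s_1,s_2)$ plane is \emph{near} if $|\Phi|\le d$ at some point of $\Omega_1\times\Omega_2$ above $S$. Start from the squares of side $\max\{1,\theta^2\}$ and keep subdividing the near ones, stopping at side $\theta^2$. Let $\cS_d$ be the resulting squares of side $d$. Above $S\in\cS_d$,
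\[
|\Phi|\ls d,\qquad\text{and}\qquad|\Phi|>d\quad\text{if }D:=d/\theta^2>1 .
\]
Let $u_{1,S},u_{2,S}$ be the corresponding parts of $P_{\Omega_j}u_j$, and $F_S=u_{1,S}u_{2,S}$. Let $u_{3,S}$ be the part of $u_3$ with $\xi\in\fc_1+\fc_2$, $|\xi^\perp|\le4\theta$, and $s$ in the sum of the two sides of $S$. Then
\[
I_\kappa=\sum_dI_{\kappa,d},\qquad I_{\kappa,d}=\sum_{S\in\cS_d}\w{F_S,u_{3,S}} .
\]

Set $(\ip,\jf)=(3,2)$ for a regular pair and $(\ip,\jf)=(2,3)$ for a singular pair. We claim that
\begin{equation}\label{overlap}
\text{the frequency supports of the $u_{1,S}$, and those of the $u_{\ip,S}$, $S\in\cS_d$, have overlap $O(\mu^C)$.}
\end{equation}
If $\theta\gs\mu^{-3}$ there are only $O(\mu^C)$ squares. Otherwise use $\p_j\varphi=(g_3-g_j)\cdot\omega+O(\theta)$ and $g_j^\perp=O(\theta)$. They give $|\p_2\varphi|\gs\mu^{-3}$ in all cases, $|\p_1\varphi-\p_2\varphi|\gs\mu^{-3}$ for a regular pair, and $|\p_1\varphi|\gs1$ for a singular pair. Since $|\varphi|\ls d$, the claim follows. The same proof applies to the near squares of a given side.

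\smallskip
\noindent\textbf{Definition of $G_\kappa$ and $H_\kappa$.} Consider a singular pair and a small constant $\theta_0$. If $\theta>\theta_0$, put $H_\kappa=0$. If $\theta\le\theta_0$, call the near squares of side $\theta$ \emph{central}, and the squares of $\cS_d$ with $d\ge\theta$ \emph{outer}. The central squares are the union of the $\cS_d$ with $d<\theta$. Put
\begin{equation}\label{Hdef}
H_\kappa=\sum_{S\text{ central}}Q_{\ge\theta^2/4}F_S+\sum_{d\ge\theta}\sum_{S\in\cS_d}Q_{\ge d/4}F_S .
\end{equation}
In both cases $G_\kappa=P_{\Omega_1}u_1P_{\Omega_2}u_2-H_\kappa$. Thus for $\theta\le\theta_0$, $\w{G_\kappa,u_3}$ is the sum of the $I_{\kappa,d}$ with $u_3$ replaced by $Q_{<h}u_3$ for some $h=h(\theta,d)\le d/4$.

\subsection{Estimates for one cap}

Let $w$ be the value of $g_1\cdot\omega$ at the centre of $\fc_1$, and $a_j=\Lambda_j(\xi_j)-ws_j$. Then $\Phi=a_3-a_1-a_2$. By \eqref{vel}, $|w-g_j\cdot\omega|\ls\mu/\lambda$ for $j=1,3$.

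\begin{lemma}\label{lem:box}
Let $\xi_1^0\in\Omega_1$, $\xi_2^0\in\Omega_2$ and $\xi_3^0=\xi_1^0+\xi_2^0$. Suppose that on the frequency support of the step wave $u_j$, the quantities $(a_j,s_j,\xi_j^\perp)$ differ from their values at $\xi_j^0$ by at most a small multiple of $\mu^{-C}(\theta^2/\lambda,\theta^2,\theta)$. With $p_0<1$ from Theorem \ref{thm:A},
\[
\iint|u_1u_2u_3|^p\ls\mu^C\lambda\theta^{-6}\Big(\lambda^{-1/2}\theta^6\prod_j|u_j|_2\Big)^p,\qquad p_0\le p\le1 .
\]
\end{lemma}
\begin{proof}
Let $q_j=\tau^2-c_j^2|\xi|^2-1$ and $\zeta_j^0=(\Lambda_j(\xi^0_j),\xi_j^0)$. Define
\[
T(y_0,y_1,y^\perp)=\big(\theta^2(y_0/\lambda+wy_1),\ \theta^2y_1\omega+\theta y^\perp\big),\qquad\tilde q_j(y)=\theta^{-2}q_j(\zeta_j^0+Ty).
\]
The linear part of $\tilde q_j$ is $2\Lambda_jy_0/\lambda+2\Lambda_j(w-g_j\cdot\omega)y_1-2c_j^2\theta^{-1}(\xi_j^0)^\perp\cdot y^\perp$. So all coefficients of $\tilde q_j$ are $O(\mu^C)$.

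The gradient $\nabla q_j(\zeta_j^0)$ is $2c_j^2\mathbf n_j$ with $\mathbf n_j=(c_j^{-2}\Lambda_j,-\xi_j^0)$. We have $\mathbf n_1+\mathbf n_2-\mathbf n_3=(\Gamma,0)$, where
\[
\Gamma=(c_1^{-2}-1)\Lambda_1+(c_2^{-2}-1)\Lambda_2-\Phi\ge\tfrac12(c^{-2}-1).
\]
Hence the vector product $\mathbf w$ of the three gradients is a constant multiple of $\Gamma(0,\xi_1^0\times\xi_2^0)$. By \eqref{angle}, $|q_j''(\mathbf w,\mathbf w)|\gs\lambda^2\theta^2$. Since $|\det T|=\theta^6/\lambda$, the vector product of the $\nabla\tilde q_j(0)$ is $\tilde{\mathbf w}=\pm\lambda^{-1}T^{-1}\mathbf w$. Thus $|\tilde q_j''(\tilde{\mathbf w},\tilde{\mathbf w})|\gs1$, and Theorem \ref{thm:A} applies with $A\ls\mu^C$.

On the $j$th surface, $d\xi=2\Lambda_j\theta^4\lambda^{-1}\delta(\tilde q_j)\,dy$. The product of the square roots of these three factors is $O(\mu^{1/2}\lambda^{-1/2}\theta^6)$. The Jacobian of the dual change of variables is $\lambda\theta^{-6}$. Finally, a step wave is dominated by $(\sum_k|e^{-it\Lambda}f_k|^2)^{1/2}$, so the Hilbert-valued form of the theorem gives the claim.
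\end{proof}

Let $u_j$ be $M_j$-waves. Let $\kappa^*$ be a double cone about $\R\omega$ of aperture $O(|\kappa|)$ containing the frequencies of all $u_{1,S}$ and $u_{\ip,S}$. Put
\[
Z_\kappa=|P_{\kappa^*}u_1|_2\,|P_{\kappa^*}u_\ip|_2,\qquad
\gamma_\kappa=\max_k\sup_\fb\ \theta^{-2}\int_\fb|\hat f_k|\,d\xi\ls1 .
\]
Here the $f_k$ are the data of $u_\jf$, and $\fb$ runs over boxes with side $\theta^2$ along $\omega$ and sides $\theta$ across. Let $\delta\le1$ be such that the frequencies of $u_1$ or of $u_\ip$ lie within $O(\delta\theta)$ of a line through the origin. Without such information, take $\delta=1$.

\begin{lemma}\label{lem:cap}
There is $\nu_0>0$ such that, for $0\le\nu\le\nu_0$,
\begin{align}
|I_{\kappa,d}|&\ls\mu^C\lambda^{3/4}M_\jf^{1/2}Z_\kappa,\label{E1}\\
|I_{\kappa,d}|&\ls(\lambda D)^C\gamma_\kappa^{\nu_0}M_\jf^{1/2-\nu_0}\delta^\nu Z_\kappa^{1-\nu}.\label{E2}
\end{align}
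For a regular pair, and for a singular pair with $u_3$ replaced by $Q_{<h}u_3$, $h\le d/4$,
\begin{equation}\label{E3}
|I_{\kappa,d}|\ls\lambda^CD^{-1/2}M_\jf^{1/2}Z_\kappa .
\end{equation}
For a singular pair without this replacement,
\begin{equation}\label{E4}
|I_{\kappa,d}|\ls D^{-1/2}M_3Z_\kappa .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{overlap}, $\sum_{S\in\cS_d}\prod_j|u_{j,S}|_2\ls\mu^CM_\jf^{1/2}Z_\kappa$. So for \eqref{E1} and \eqref{E3} it suffices to bound one square by a multiple of $\prod_j|u_{j,S}|_2$.

\smallskip
\noindent\textbf{Proof of \eqref{E1}.} If $D>1$, the modulation splitting and \eqref{L4} give the factor $\mu^Cd^{-1/2}(\lambda d)^{1/2}=\mu^C\lambda^{1/2}$. Let $D=1$. Then $a_1$ and $a_3$ vary by $O(\mu^C\theta^2/\lambda)$ above $S$. Cut the support of $u_{2,S}$ into slices on which $a_2$ varies by $\theta^2/\lambda$.

At most $O(\mu^C\lambda^{1/2})$ slices allow $|\Phi|\le\lambda^{-1/2}\theta^2$. For each of them, cut the three supports into $O(\mu^C)$ pieces and apply Lemma \ref{lem:box} with $p=1$ to the triples that interact. This gives the factor $\mu^C\lambda^{1/2}$, and Cauchy--Schwarz over these slices gives $\mu^C\lambda^{3/4}$. On the union of the other slices, the modulation splitting gives $\mu^C(\lambda^{-1/2}\theta^2)^{-1/2}(\lambda\theta^2)^{1/2}=\mu^C\lambda^{3/4}$.

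\smallskip
\noindent\textbf{Proof of \eqref{E3} and \eqref{E4}.} If $D=1$ or $\theta\gs\lambda^{-3}$, then $D\ls\lambda^6$ and \eqref{E1} suffices. Otherwise use the modulation splitting. The factor of high modulation costs $d^{-1/2}$. In the cases covered by \eqref{E3}, the other two factors have velocities whose $\omega$ components differ by $\gs\lambda^{-3}$. Integrating first in $s$ in \eqref{bil}, their product costs $\lambda^{3/2}\theta$. This proves \eqref{E3}. The only further term in \eqref{E4} is bounded using
\[
\|Q_{\ge d/4}u_3\|_{L^1L^2}\ls M_3/d,\qquad\|F_S\|_{L^\infty L^2}\ls(d\theta^2)^{1/2}|u_{1,S}|_2|u_{2,S}|_2 .
\]

\noindent\textbf{Proof of \eqref{E2}.} Here we suppress factors $(\lambda D)^C$. Cut the frequencies of $P_{\Omega_1}u_1$, $P_{\Omega_2}u_2$ and $u_3$ by a dyadic grid of boxes whose sides are a small multiple of $\lambda^{-C}(\theta^2,\theta,\theta)$. Denote the pieces by $u_{j,\fb}$. Measure amplitudes in units of $\theta^2$ and space-time volume in units of $\theta^{-6}$. Then
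\[
|I_{\kappa,d}|\le Y:=\sum\iint|u_{1,\fb_1}u_{2,\fb_2}u_{3,\fb_3}|,
\]
summed over the triples that interact above $\cS_d$. By \eqref{overlap}, each box of $u_1$ or $u_\ip$ lies in $O((\lambda D)^C)$ triples. Lemma \ref{lem:box}, Cauchy--Schwarz in $\xi$ and \eqref{L4} give
\begin{gather*}
\iint\prod_j|u_{j,\fb_j}|^{p_0}\ls\prod_j|u_{j,\fb_j}|_2^{p_0},\qquad\|u_{j,\fb}\|_\infty\ls|u_{j,\fb}|_2,\qquad\|u_{\jf,\fb}\|_\infty\ls\gamma_\kappa,\\
\sup_{t,x}\sum_\fb|u_{j,\fb}|^2\ls1,\qquad\sum_\fb\iint|u_{\jf,\fb}|^4\ls M_\jf .
\end{gather*}
For $j=1$ or $j=\ip$ the second bound gains a factor $\delta$, because the tube in the definition of $\delta$ meets each box in measure $O(\delta^2\theta^4)$. The first line therefore gives
\[
Y\ls(\gamma_\kappa\delta)^{1-p_0}M_\jf^{p_0/2}Z_\kappa .
\]
Next split each integral according to whether $|u_{\jf,\fb}|\le\beta$ or not. Use the first line on the first part and the second line on the other. We get
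\[
Y\ls\beta^{1-p_0}M_\jf^{p_0/2}Z_\kappa+\beta^{-3}M_\jf,\qquad\text{hence}\qquad Y\ls M_\jf Z_\kappa^{3/(4-p_0)} .
\]
Since $3/(4-p_0)<1$, a geometric mean with small weight on the last bound proves \eqref{E2}.
\end{proof}

\subsection{Summation over caps and proof of Proposition \ref{prop:tri}}

\begin{lemma}\label{lem:sum}
{\rm(i)} At most $O(\lambda^2M_\jf\gamma^{-C})$ caps satisfy $\gamma_\kappa>\gamma$.

{\rm(ii)} Let $0<\nu<1$. Suppose that $W_\kappa(u_1,u_\ip)\ge0$ is subadditive in each argument and that $W_\kappa\ls\delta^\nu Z_\kappa^{1-\nu}$. Then for every finite set $\mathcal K$ of caps,
\[
\sum_{\kappa\in\mathcal K}W_\kappa\ls_\nu(\#\mathcal K)^{2\nu}(M_1M_\ip)^{(1-\nu)/2}.
\]
\end{lemma}
\begin{proof}
(i) It suffices to treat one function $f$ with $\|\hat f\|\le1$. Suppose that $J$ caps have boxes $\fb_\kappa$ with $\int|\hat f|e_\kappa>\gamma$, where $e_\kappa=\theta^{-2}\mathbf 1_{\fb_\kappa}$. By Cauchy--Schwarz, $J^2\gamma^2\le\sum_{\kappa,\kappa'}\int e_\kappa e_{\kappa'}$. For $\theta'\le\theta$, the volume of the intersection gives
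\[
\int e_\kappa e_{\kappa'}\ls\min\big\{(\theta'/\theta)^2,\ \theta'/|\omega_\kappa-\omega_{\kappa'}|\big\}.
\]
For fixed $\kappa$ this exceeds $\gamma^2/2$ for only $O(\lambda^2\gamma^{-C})$ caps $\kappa'$. Hence $J\ls\lambda^2\gamma^{-C}$.

(ii) Let $J=1+\#\mathcal K$. Let $O_\kappa$ be the union of the cones $(\kappa')^*$ with $\kappa'\in\mathcal K$ and $|\kappa'|\le J^{-2/\nu}|\kappa|$. The part of $u_1$ or $u_\ip$ in $O_\kappa$ is a sum of at most $J$ pieces with $\delta=J^{-2/\nu}$. Summed over $\mathcal K$, these pieces contribute $O((M_1M_\ip)^{(1-\nu)/2})$. The sets $\kappa^*\setminus O_\kappa$ have overlap $O_\nu(\log J)$. So the remaining parts satisfy $\sum_\kappa Z_\kappa\ls(M_1M_\ip)^{1/2}\log J$, and H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Consider a regular pair. Take the geometric mean of \eqref{E1}, \eqref{E3} and \eqref{E2} with weights $1-\alpha-\alpha'$, $\alpha$ and $\alpha'$, where $\alpha'\ll\alpha\ll1$. The resulting power of $D$ is negative, so we can sum over $d$. For a fixed $\nu_1>0$ and all small $\nu$ we obtain
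\[
|I_\kappa|\ls\mu^C\lambda^{4/5}\gamma_\kappa^{\nu_1}M_\jf^{1/2-\nu_1}\,\delta^\nu Z_\kappa^{1-\nu}.
\]
Keep $u_\jf$ fixed and group the caps by the dyadic size $\gamma\ls1$ of $\gamma_\kappa$. Lemma \ref{lem:sum} gives
\[
\sum_\kappa|I_\kappa|\ls\mu^C\lambda^{4/5}M_\jf^{1/2-\nu_1}(M_1M_\ip)^{(1-\nu)/2}\sum_\gamma\gamma^{\nu_1}(\lambda^2M_\jf\gamma^{-C})^{2\nu}.
\]
For $\nu\ll\nu_1$ this is a bound of the form \eqref{cube}. Part (a) follows.

For a singular pair, \eqref{E1} and \eqref{E2} persist with $Q_{<h}u_3$ by (F3), and $D\ls1$ when $\theta>\theta_0$. So the same argument proves \eqref{G}, after decreasing $r$. Now fix $r$ and repeat the argument with \eqref{E4} in place of \eqref{E3}. For every small $\alpha$ there is $\nu>0$ with
\[
\sum_\kappa|I_\kappa|\ls M_3^{1/2+\alpha}(M_1M_2)^{(1-\nu)/2}.
\]
Choose $\alpha$ with $1/2+\alpha<1/r'$. Then \eqref{H} follows from (F1) and \eqref{G}.
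\end{proof}

\subsection{Proof of Proposition \ref{prop:quad}}

Fix a singular pair and a cap with $\theta\le\theta_0$. For a velocity $\mathbf v$ define the ray transform
\[
X^\ell_{\mathbf v}F(t,x)=\int_{|t'|\le\ell^{-2}}|F(t+t',x+t'\mathbf v)|\,dt'.
\]
Let $\varrho\le\theta\le\ell\le1$. Consider pieces $u_{j,i}=P_{\Omega_{j,i}}u_j$, $j=1,2$. For each $j$ the sets $\Omega_{j,i}\subset\Omega_j$ are assumed to have bounded overlap. Each lies in a tube of radius $O(\varrho)$ whose direction is within $O(\theta)$ of $\omega$.

\begin{lemma}\label{lem:ray}
{\rm(a)} Suppose that $|\mathbf v_i^\perp|\ls\ell$, and that $|(\mathbf v_i-g_j)\cdot\omega|\sim1$ on the convex hull of $\Omega_j$ for $j=1,2$. Then
\[
\ell\Big\|\sum_iX^\ell_{\mathbf v_i}(u_{1,i}u_{2,i})\Big\|_{L^2_{t,x}}\ls\min\big\{Z_\kappa^{1/2},\ \min(\delta,\varrho/\theta)^{1/2}Z_\kappa\big\}.
\]
{\rm(b)} If all $\Omega_{j,i}$ have diameter $O(\ell)$, then
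\[
\ell^{-1/2}\Big\|\sum_i|u_{1,i}u_{2,i}|\Big\|_{L^2_{t,x}}\ls\min\big\{Z_\kappa^{1/2},\ \min(\delta,\varrho/\ell)^{1/6}Z_\kappa\big\}.
\]
\end{lemma}
\begin{proof}
(a) Write $X=X^\ell_{\mathbf v_i}$. Let $u$ be a free wave with data $f$ and frequencies in $\Omega_j$. Along a ray, $u$ has time frequency $\mathbf v_i\cdot\xi-\Lambda_j(\xi)$. This function has $s$-derivative of size one and varies by $O(\ell^2)$ with $\xi^\perp$. Let $u^J$ be the parts of $u$ in slabs $s\in J$ with $|J|=\ell^2$. Plancherel's theorem on the ray gives
\begin{equation}\label{ray}
X(u^2)\ls\ell^2\|f\|^2,\qquad X(u^2)(t,x)\ls\sum_J\int\w{\ell^2t'}^{-2}|u^J(t+t',x+t'\mathbf v_i)|^2\,dt'.
\end{equation}
By the second bound and \eqref{L4}, $\|X(u^2)\|_{L^2_{t,x}}\ls\ell^{-1}\|f\|^2$.

Since $C_1$ is large, \eqref{angle} gives $|g_1^\perp-g_2^\perp|\gs\theta$. For fixed $s$, the level curves in \eqref{bil} are convex and are restricted to a disc of radius $O(\min(\delta\theta,\varrho))$. So for two slab pieces, translated arbitrarily, the integral in \eqref{bil} is $O(\ell^2\min(\delta,\varrho/\theta))$. Combine this with $X(u_1u_2)^2\le X(u_1^2)X(u_2^2)$ and \eqref{ray}. We find
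\[
\ell\|X(u_{1,i}u_{2,i})\|_{L^2_{t,x}}\ls\min(\delta,\varrho/\theta)^{1/2}|u_{1,i}|_2|u_{2,i}|_2 .
\]
Summing over $i$ gives the second bound in (a).

For the first bound it suffices, by Cauchy--Schwarz, to show that $Y=\sum_iX^\ell_{\mathbf v_i}(u_{j,i}^2)$ satisfies $\iint Y^2\ls\ell^{-2}\sum_k\|f_k\|^2$. Here the $f_k$ are the data of $P_{\Omega_j}u_j$. At times farther than $\ell^{-2}$ from all endpoints of the $J_k$, the function $Y$ involves at most one free wave. These times contribute $O(\ell^{-2}\sum_k\|f_k\|^4)$. At other times \eqref{ray} gives $Y\ls\ell^2\sum'\|f_k\|^2$, summed over those $J_k$ with an endpoint within $\ell^{-2}$ of $t$. Also $\int Y\,dx\ls\ell^{-2}$. Integration in $t$ gives the claim.

(b) By Bernstein's inequality and \eqref{str} with $(q,p)=(4,3)$, a free wave in a tube of length $\ell$ and radius $\varrho'$ satisfies $\|u\|_{L^4}\ls\ell^{1/4}(\varrho'/\ell)^{1/6}\|f\|$. This gives the second bound. It also gives $\iint(\sum_i|u_{j,i}|^2)^2\ls\ell\sum_k\|f_k\|^4$, hence the first.
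\end{proof}

Divide the left sides of (a) and (b) by $(\varrho/\theta)^{1/24}$ and $(\varrho/\ell)^{1/24}$ respectively. Let $W_\kappa$ be the supremum over all admissible choices, the constants in the hypotheses being fixed. Then $W_\kappa$ satisfies the assumptions of Lemma \ref{lem:sum}(ii) for all $\nu\le1/24$. Hence for every $p>1$ there is $\nu>0$ with
\begin{equation}\label{Wsum}
\|(W_\kappa)\|_{\ell^p}\ls(M_1M_2)^{(1-\nu)/2}.
\end{equation}

We also need a kernel bound. Let $\chi_\fq$ be a smooth partition of unity adapted to cubes $\fq$ of side $\theta$, and let $\mathbf v_\fq$ be $\nabla\Lambda_b$ at the centre of $\fq$. Suppose that $\max(h,h')\gs\theta^2$. The operator $\mathcal M_\fq=(m\chi_\fq)(D)L^{-1}Q_{\ge h}Q_{\ge h'}$ has kernel
\[
k(t)\int e^{i(x\cdot\xi-t\Lambda_b)}m\chi_\fq\,d\xi,
\]
where $|k(t)|\ls\w{\theta^2t}^{-10}$. Integration by parts bounds it by $C\theta^3\w{\theta^2t}^{-2}\w{\theta(x-t\mathbf v_\fq)}^{-4}$. So $|\mathcal M_\fq F|$ is dominated by an average of translates of $X^\theta_{\mathbf v_\fq}F$. Since $X^\theta_{\mathbf v}F\le\theta^2X^\theta_{\mathbf v}X^\theta_{\mathbf v}F$, we get
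\begin{equation}\label{kernel}
\|\mathcal M_\fq F\|_{L^2_{t,x}}\ls\|X^\theta_{\mathbf v_\fq}F\|_{L^2_{t,x}},\qquad
|\w{F,\mathcal M_\fq F'}|\ls\theta^2\|X^\theta_{\mathbf v_\fq}F\|_{L^2_{t,x}}\|X^\theta_{\mathbf v_\fq}F'\|_{L^2_{t,x}}.
\end{equation}
The same holds with a single cutoff $Q_{\ge h}$, $h\gs\theta^2$. If $\fq$ is within $O(\theta)$ of the frequencies of some $F_S$, then $\mathbf v_\fq$ is admissible in Lemma \ref{lem:ray}(a), by \eqref{vel} and the smallness of $\theta_0$.

\smallskip
\noindent\textbf{Proof of \eqref{Hstr}.} We use Bernstein's inequality from $L^2_x$ to $L^8_x$. By \eqref{kernel} and Lemma \ref{lem:ray}(a), a central square contributes $\theta^{9/8}\theta^{-1}|u_{1,S}|_2|u_{2,S}|_2$. By \eqref{L4}, an outer square contributes $(d\theta^2)^{3/8}d^{-1}d^{1/2}|u_{1,S}|_2|u_{2,S}|_2$. Sum over $S$, over $d\ge\theta$ and over the caps of a given size by Cauchy--Schwarz. The result is $\theta^{1/8}|u_1|_2|u_2|_2$, which is summable in $\theta$.

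\smallskip
\noindent\textbf{Proof of \eqref{HH}.} Primes refer to the second product. The argument is symmetric, so assume $\theta'\le\theta$. The pairing vanishes unless $|\omega_\kappa\mp\omega_{\kappa'}|\ls\theta$. Cut the frequencies of $u_1$ and $u_2$ into parallel tubes of width $\theta'$ and direction $\omega_{\kappa'}$. Since $H'_{\kappa'}$ has frequencies within $4\theta'$ of its axis, each tube interacts with $O(1)$ others. Retain in each $F_S$ only those products. By \eqref{overlap}, for squares of one kind and size they form a family as in Lemma \ref{lem:ray} with $\varrho=\theta'$.

Pair the terms of \eqref{Hdef} of one kind, side $\ell$ and cutoff $h$ with the primed terms of one kind, side $\ell'$ and cutoff $h'$.

\smallskip
\noindent\textbf{Case 1. The unprimed squares are outer, or $\ell'>\theta$.} Then $\max(h,h')\gs\max(\ell,\ell')$, so the multiplier of $L^{-1}Q_{\ge h}Q_{\ge h'}$ is $O((\ell\ell')^{-1/2})$. By Lemma \ref{lem:ray}(b) the pairing is
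\[
O\big((\theta'/\ell)^{1/24}(\theta'/\ell')^{1/24}W_\kappa W'_{\kappa'}\big).
\]

\noindent\textbf{Case 2. The unprimed squares are central and $\ell'\le\theta$.} The frequencies of each product meet $O(1)$ cubes $\fq$. Apply \eqref{kernel} for each $\fq$ that meets both families, and then Cauchy--Schwarz in $\fq$. For nonnegative functions, $\sum_\fq\|Y_\fq\|^2\le\|\sum_\fq Y_\fq\|^2$. So we may apply Lemma \ref{lem:ray}(a), with ray parameter $\theta$, to both families. The pairing is $O((\theta'/\theta)^{1/24}W_\kappa W'_{\kappa'})$. There are $O(1+\log(\theta/\theta'))$ values of $\ell'$ in this case.

\smallskip
Summing the two cases,
\[
|\w{H_\kappa,m(D)L^{-1}H'_{\kappa'}}|\ls(\theta'/\theta)^{1/25}W_\kappa W'_{\kappa'}.
\]
If $\theta'=2^{-i}\theta$, each $\kappa$ interacts with $O(4^i)$ caps $\kappa'$, and each $\kappa'$ with $O(1)$ caps $\kappa$. By H\"older's inequality the total is bounded by
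\[
\sum_{i\ge0}2^{-i/25}4^{i/p'}\|W\|_{\ell^{p'}}\|W'\|_{\ell^p}.
\]
Take $p'=100$. Then \eqref{Wsum} and (F1) give \eqref{HH}. \qed

\section{Higher order energy estimate}

Let $U\in C([0,T],H^N)$ solve \eqref{diag}, and extend it by the linear flow outside $[0,T]$. Put
\begin{gather*}
U^\sharp=P_\cF U_b,\qquad U^\flat=(U_b-U^\sharp,U_e),\qquad\cE(t)=\|U(t)\|_{H^N},\qquad\cA(t)=\|U(t)\|_{W^{[N/2],8}},\\
\|U\|_X=\big\|2^{kN}\|P_kU_b^\flat\|_{\cU^2}\big\|_{\ell^2_k}+\big\|2^{k(N-2)}\|P_kU_e\|_{\cU^2}\big\|_{\ell^2_k}+\|U^\sharp\|_{\cV^r}.
\end{gather*}
In this section and the next we assume
\begin{equation}\label{BA}
\sup_{[0,T]}\cE+\|\cA\|_{L^2(0,T)}+\|U\|_X\le\ve_1\ll1 .
\end{equation}
Sobolev embedding and the product estimates give $\cA\ls\cE$ and
\begin{equation}\label{prod}
\|\cN\|_{H^{N-1}}\ls\cA\cE,\qquad\|P_lU\|_{L^\infty}\ls2^{-l(N/2-3)}\cA,\qquad\|P_l\cN\|_{L^\infty}\ls2^{-l(N/2-3)}\cA^2 .
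\end{equation}
Fix a large integer $K_0=K_0(c)$. Then fix $k_0$ so that $\cF\subset\{|\xi|\le2^{k_0-K_0-10}\}$. From now on $(\cdot,\cdot)$ is the inner product of $L^2_x$.

\begin{proposition}\label{prop:energy}
Under \eqref{BA}, $\sum_{k\ge k_0}2^{2kN}\|P_kU_e(t)\|^2\ls\ve^2+\ve_1^3$ on $[0,T]$.
\end{proposition}

\subsection{Good unknown}

Define $\sigma=\sigma(n)$ and $a=a(n)$ by
\[
\sigma(0)=0,\qquad\sigma'=\sqrt{\fh'(n)/(1+n)},\qquad c+a=\sqrt{(1+n)\fh'(n)} .
\]
Then $\sigma-cn=O(n^2)$, $a=O(n)$, and
\[
\p_t\sigma+v\cdot\nabla\sigma+(c+a)\dv v=0,\qquad\p_tv+\textstyle\sum_jv_j\nabla v_j+(c+a)\nabla\sigma+E=0 .
\]
Let $\cR=|\nabla|^{-1}\dv$ and $\beta=\Lambda_e|\nabla|^{-1}-c$. At high frequency $\beta$ has order $-2$. The good unknown is
\[
W=\cR U_e+i(\sigma-cn)=\cR v+i\sigma+i\beta n,\qquad U_e=-\nabla|\nabla|^{-1}\big(W-i(\sigma-cn)\big).
\]
Using $|\nabla|^{-1}-\Lambda_e\beta=c\beta|\nabla|$, we compute
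\begin{equation}\label{Weq}
(\p_t+i\Lambda_e)W=-\cR\Big(\sum_jv_j\nabla v_j+a\nabla\sigma\Big)-i(v\cdot\nabla\sigma+a\dv v)-\beta\big(|\nabla|(\sigma-cn)+i\dv(nv)\big).
\end{equation}
Let $W_k=P_kW$ for $k\ge k_0-3$, and $\cT=v\cdot\nabla+ia|\nabla|$. Since $|\nabla|v_L=-\nabla\cR v$,
\begin{equation}\label{Wk}
(\p_t+i\Lambda_e)W_k=-\cT W_k+R_k,
\end{equation}
where
\begin{align*}
R_k={}&-\sum_j[P_k\cR,v_j]\nabla v_j-[P_k\cR,a]\nabla\sigma-i[P_k,v]\cdot\nabla\sigma-i[P_k,a]\dv v\\
&+v\cdot|\nabla|P_kv_T+i\cT\beta P_kn-P_k\beta\big(|\nabla|(\sigma-cn)+i\dv(nv)\big).
\end{align*}
For a multiplier $m$ of order zero, Bony's decomposition gives the usual commutator bound (compare \cite[Lemma 2.100]{BCD})
\begin{equation}\label{comm}
\big\|2^{kN}\|[P_km(D),f]\nabla g\|\big\|_{\ell^2_k}\ls\|f\|_{W^{1,\infty}}\|g\|_{H^N}+\|g\|_{W^{1,\infty}}\|f\|_{H^N}.
\end{equation}
Since $\|v_T\|_{H^{N+1}}\ls\cE$, it follows that
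\begin{equation}\label{Rk}
\big\|2^{kN}\|R_k\|\big\|_{\ell^2_k}\ls\cA\cE .
\end{equation}

\subsection{Normal form}

Let $l\le k-K_0$. For a symbol $m(\eta,\zeta)$ supported in $|\eta|\ls2^l$, $|\zeta|\sim2^k$, let
\[
[m]=\max_{|\alpha|+|\alpha'|\le8}2^{l|\alpha|+k|\alpha'|}\|\p_\eta^\alpha\p_\zeta^{\alpha'}m\|_{L^\infty},\qquad
T_m(f,g,h)=\iint m\,\hat f(\eta)\hat g(\zeta)\overline{\hat h(\eta+\zeta)}\,d\eta d\zeta .
\]
Assign types to $f,g,h$, and signs $\iota_f,\iota_g=\pm$, $\iota_h=+$. Write $Lf=(\p_t+i\iota_f\Lambda_f)f$, and similarly for $g$ and $h$. Let $\Psi=\Lambda_h(\eta+\zeta)-\iota_f\Lambda_f(\eta)-\iota_g\Lambda_g(\zeta)$ and $\tilde m=m/\Psi$. Then
\begin{equation}\label{NF}
iT_m(f,g,h)=\frac d{dt}T_{\tilde m}(f,g,h)-T_{\tilde m}(Lf,g,h)-T_{\tilde m}(f,Lg,h)-T_{\tilde m}(f,g,Lh).
\end{equation}

\begin{lemma}\label{lem:NF}
Let $f$ have frequency $O(2^l)$, and let $g,h$ have frequency $\sim2^k$. Then
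\begin{align}
|T_m(f,g,h)|&\ls[m]\|f\|_{L^\infty}\|g\|\|h\|,\label{Tm}\\
|T_m(f,\cT g,h)+T_m(f,g,\cT h)|&\ls2^l[m]\,\cA\|f\|_{L^\infty}\|g\|\|h\|.\label{cancel}
\end{align}
Suppose that at least one of $g,h$ has type $e$. If both have type $e$ and $\iota_g=+$ {\rm(Case A)}, then $[\tilde m]\ls2^{Cl}[m]$. Otherwise {\rm(Case B)}, $[\tilde m]\ls2^{-k}[m]$.
\end{lemma}
\begin{proof}
We have $T_m(f,g,h)=(Sg,h)$, where
\[
Sg(x)=\iint K(y,z)f(x-y)g(x-z)\,dydz,\qquad\iint|K|(1+2^k|z|)\ls[m].
\]
This gives \eqref{Tm}. On frequencies $\sim2^k$, the operator $\cT$ is a sum of terms $\phi\mathfrak d$. Here $\phi\in\{v_j,a\}$ is real and $\mathfrak d$ is a skew-adjoint first order multiplier localized at that frequency. The corresponding part of \eqref{cancel} is $((S\phi\mathfrak d-\mathfrak d\phi S)g,h)$, and
\[
S\phi\mathfrak d-\mathfrak d\phi S=[S,\phi]\mathfrak d+\phi[S,\mathfrak d]+[\phi,\mathfrak d]S .
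\]
By the kernel bounds, the three commutators have norms $O(2^{-k}[m]\|f\|_\infty\|\nabla\phi\|_\infty)$, $O([m]\|\nabla f\|_\infty)$ and $O(\|\nabla\phi\|_\infty)$. This proves \eqref{cancel}.

In Case A, $|\Psi|\ge\Lambda_e(\eta)-c|\eta|\gs2^{-l}$, and the normalized derivatives of $\Psi$ are $O(2^l)$. In Case B, $|\Psi|\sim2^k$ because $c<1$ and $K_0$ is large, and its normalized derivatives are $O(2^k)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}

By \eqref{Wk}, with $\phi$ and $\mathfrak d$ as above,
\begin{equation}\label{dE}
\frac d{dt}\|W_k\|^2=-\sum([\phi,\mathfrak d]W_k,W_k)+2\Re(R_k,W_k).
\end{equation}
Each of $a$, $\sigma$ and $W$ is linear in $(U,\bar U)$ up to a remainder that is $O(\cA\cE)$ in $H^N$ and $O(\cA^2)$ in $W^{1,\infty}$. Also $\sigma-cn$ is a multiple of $n^2$ up to $O(\cA^2\cE)$ in $H^N$. Multiply \eqref{dE} by $2^{2kN}$ and sum over $k\ge k_0$. By \eqref{comm}, the right side equals its cubic part up to $O(\cA^2\cE^2)$. The time integral of this error is $O(\ve_1^4)$. We decompose the cubic part dyadically.

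\smallskip
\noindent\textbf{Case 1. All three frequencies exceed $2^{k-K_0}$.} Each term is the integral of a product of three Fourier multipliers of $U,\bar U$, of polynomial growth. No singular pair occurs, by the choice of $k_0$. By \eqref{tri} and \eqref{BA}, these terms contribute
\[
\ve_1^3\sum_k\ \sum_{k_1,k_2>k-K_0}2^{2kN}2^{C\max(k,k_1,k_2)}2^{-(N-2)(k+k_1+k_2)}\ls\ve_1^3 .
\]

\noindent\textbf{Case 2. One frequency is $2^l$ with $l\le k-K_0$.} The other two are $\sim2^k$. The terms have the form $\Re T_m(f,g,h)$. Here $f$, $g$ and $h$ are components of $P_lU$, $\tilde P_kU$ and $\tilde P_kU_e$, and $f,g$ may be conjugated. Every derivative on a high frequency in \eqref{dE} is offset by a commutator, by $\beta$, or by the factor $\Lambda_b^{-1}$ in $v_T$. Hence $[m]\ls2^l$. We integrate \eqref{NF} in time.

In Case B, the factor $2^{-k}$ compensates for the derivative lost in \eqref{prod}. After summation in $l$ and $k$, the boundary terms are $O(\cE^3)$ and the integrands are $O(\cA^2\cE^2)$.

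In Case A, first replace $U_e$ by $-\nabla|\nabla|^{-1}W$ in $g$ and $h$. By \eqref{Tm} this costs $O(\cA^2\cE^2)$. Absorbing the multipliers in $m$, we have $g=h=\tilde P_kW$. Now use \eqref{Wk} for $Lg$ and $Lh$. The two terms containing $\cT$ are bounded together by \eqref{cancel}. The others are bounded by \eqref{Tm}, \eqref{prod} and \eqref{Rk}. Again the boundary terms are $O(\cE^3)$ and the integrands are $O(\cA^2\cE^2)$.

\smallskip
Therefore $\sum_{k\ge k_0}2^{2kN}\|W_k(t)\|^2\ls\ve^2+\ve_1^3$. Since $\|\sigma-cn\|_{H^N}\ls\ve_1^2$, the proposition follows. \qed

\section{Space-time estimates and proof of Theorem \ref{thm}}

\subsection{Estimate of $U^\sharp$}

\begin{lemma}\label{lem:sharp}
Under \eqref{BA}, $U^\sharp=\tilde U+\cB$ with
\[
\|\tilde U\|_{\cV^{r'}}\ls\ve+\ve_1^2,\qquad\|\cB\|_{\cV^r}+\|\cB\|_{L^2L^8}\ls\ve_1^2 .
\]
Each component of $\cB$ is a finite sum of terms $m(D)\sum_\kappa L^{-1}H_\kappa$, where $m$ is smooth near $\cF$ and the two inputs have $\cU^2$ norm $O(\ve_1)$.
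\end{lemma}
\begin{proof}
The source $\mathbf 1_{[0,T]}P_\cF\cN_b$ is exactly quadratic. Test it against $w\in\cV^r$ with frequencies in $\cF$. Up to conjugation and relabelling, every term is one of the two integrals in \eqref{tri}, plus a part involving $\Pi$. By \eqref{sep}, this part is present only when $w$ plays the role of $u_3$. In that case $u_1$ and $u_2$ come from $U^\flat$. By \eqref{tri}, \eqref{BA} and (F2), the Duhamel integral of all other terms is $O(\ve_1^2)$ in $\cV^{r'}$.

For a singular pair write
\[
\int_0^te^{-i(t-s)\Lambda_b}(G_\kappa+H_\kappa)\,ds=\Big[\int_0^te^{-i(t-s)\Lambda_b}G_\kappa\,ds-e^{-it\Lambda_b}(L^{-1}H_\kappa)(0)\Big]+L^{-1}H_\kappa(t).
\]
Each $L^{-1}H_\kappa$ tends to zero in $L^2_x$ as $|t|\to\infty$. So by \eqref{H} and (F2), finite sums of these functions are $O(\ve_1^2)$ in $\cV^r$. By \eqref{G}, finite sums of the brackets are then $O(\ve_1^2)$ in $\cV^{r'}$. By \eqref{Hstr}, $\sum_\kappa L^{-1}H_\kappa$ converges in $L^2L^8$ with norm $O(\ve_1^2)$. The series of the left sides converges in $L^\infty L^2$ by dominated convergence. The variation bounds pass to the limits by weak lower semicontinuity, after modification on a null set of times. The last terms, with the output multipliers from $\cN_b$, define $\cB$.
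\end{proof}

\subsection{Estimate of $U^\flat$}

\begin{lemma}\label{lem:flat}
Under \eqref{BA}, $\|U\|_X+\|\cA\|_{L^2(0,T)}\ls\ve+\ve_1^2$.
\end{lemma}
\begin{proof}
The terms of order at least three occur only in $\cN_e$, and are $O(\ve_1^3)$ in $L^1H^{N-1}$. By (F2), it remains to test the quadratic terms, cut off to $[0,T]$, against $w$ of frequency $2^k$ with $\|w\|_{\cV^2}\le1$. If $w$ has type $b$, its frequencies avoid $\cF$.

\smallskip
\noindent\textbf{Case 1. Singular pairs.} These occur for boundedly many $k$. By \eqref{sep}, $w$ is one of $u_1,u_2$, the other comes from $U^\flat$, and $u_3=m(D)U^\sharp$ with $m$ smooth near $\cF$. Put the time cutoff on $w$ and write the term as
\[
\sum_\kappa\w{G_\kappa,m(D)U^\sharp}+\sum_\kappa\w{H_\kappa,m(D)\tilde U}+\sum_\kappa\w{H_\kappa,m(D)\cB}.
\]
In the last sum we may expand $\cB$ term by term, since $H_\kappa\in L^1L^2$ and the series for $\cB$ converges weak-$*$ in $L^\infty L^2$. By \eqref{G}, \eqref{H}, \eqref{HH} and Lemma \ref{lem:sharp}, the total is $O(\ve_1^2)$.

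\smallskip
\noindent\textbf{Case 2. Other terms with $k<k_0$, or with both input frequencies above $2^{k-K_0}$.} For input frequencies $2^{k_1}$ and $2^{k_2}$, \eqref{tri} gives $\ve_1^22^{C\max(k_1,k_2)}2^{-(N-2)(k_1+k_2)}$. This is summable with the weight $2^{kN}$.

\smallskip
In the remaining cases $k\ge k_0$, one input has frequency $2^l$ with $l\le k-K_0$, and the other has frequency $\sim2^k$.

\smallskip
\noindent\textbf{Case 3. The high frequency input has type $b$.} By \eqref{diag} it carries a factor $\Lambda_b^{-1}$. So \eqref{tri} bounds the contribution by
\[
\ve_12^{-k/10}\|\tilde P_kU_b\|_{\cU^2}\quad\text{for }\cN_b,\qquad\ve_12^{9k/10}\|\tilde P_kU_b\|_{\cU^2}\quad\text{for }\cN_e .
\]
Both are acceptable for the weights in $X$. This is where the exponent of $\lambda$ in \eqref{tri} must not exceed one.

\smallskip
\noindent\textbf{Case 4. The high frequency input has type $e$.} The terms are $\int_0^TT_m(f,g,w)\,dt$, where $f$ and $g$ are components of $P_lU$ and $\tilde P_kU_e$ or their conjugates. For $\cN_b$ we have $[m]\ls1$, and we are in Case B of Lemma \ref{lem:NF}. For $\cN_e$ we have $[m]\ls2^k$. By (F3),
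\[
\|Q_{\ge1}w\|_{L^2L^2}+\|Q_{<1}w\|_{L^\infty L^2}+\|LQ_{<1}w\|_{L^2L^2}\ls1 .
\]
Use \eqref{Tm} for $Q_{\ge1}w$ and \eqref{NF} for $Q_{<1}w$. The sum over $l$ is $O(y_k)$ for $\cN_b$ and $O(2^{2k}y_k)$ for $\cN_e$, where
\[
y_k=\ve_1\big(\|\tilde P_kU_e(0)\|+\|\tilde P_kU_e(T)\|\big)+\|\cA\tilde P_kU_e\|_{L^2([0,T],L^2)}+2^{-k}\|\tilde P_k\cN_e\|_{L^2([0,T],L^2)} .
\]
By \eqref{BA} and \eqref{prod}, $\|2^{kN}y_k\|_{\ell^2}\ls\ve_1^2$.

\smallskip
Together with Lemma \ref{lem:sharp}, this bounds $\|U\|_X$. Finally, \eqref{str} with $(q,p)=(2,8)$ holds on $\cU^2$, hence on $\cV^{r'}$. Therefore
\[
\|\cA\|_{L^2}\ls\sum_k2^{k(N/2+C)}\|P_kU^\flat\|_{\cU^2}+\|\tilde U\|_{\cV^{r'}}+\|\cB\|_{L^2L^8}\ls\ve+\ve_1^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Near the equilibrium, \eqref{EM} is symmetrizable hyperbolic. It has a unique local solution in $C([0,T],H^N)$, which continues as long as its $H^N$ norm stays small \cite{Ka}. We have $\cN_b\in C([0,T],H^N)$ and $\cN_e\in C([0,T],H^{N-1})$. So the left side of \eqref{BA} is finite and continuous in $T$, and it is $O(\ve)$ at $T=0$.

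The norm $X$ controls $U_b$ in $H^N$, as well as the frequencies $k<k_0$ of $U_e$. Thus Proposition \ref{prop:energy} and Lemma \ref{lem:flat} improve \eqref{BA} to
\[
\sup_{[0,T]}\cE+\|\cA\|_{L^2(0,T)}+\|U\|_X\le C_2(\ve+\ve_1^{3/2}).
\]
Take $\ve_1=4C_2\ve$ and $\ve_0$ small. By continuity the solution is global and \eqref{BA} holds for all $T$. This gives the stated bounds.

Each $e^{it\Lambda_\alpha}P_kU_\alpha(t)$, $\alpha\in\{b,e\}$, has finite $r$-variation on $[0,\infty)$, so it converges in $L^2$. With the uniform $H^N$ bound, this shows that $e^{it\Lambda_\alpha}U_\alpha(t)$ converges in $H^s$ for all $s<N$ to an element of $H^N$. This is the scattering statement. \qed

\appendix
\section{A trilinear restriction estimate}

Estimates of the following kind, in the optimal range up to the endpoint, are due to Bejenaru \cite{Be2}. We need only some exponent below one, but with polynomial control of the constant, so we include a proof. It uses the broad--narrow dichotomy of Bourgain--Guth \cite{BG}, a gain from localization to a slab as in \cite{Be1}, and an $\epsilon$-removal argument of the type used in \cite{TV}.

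\begin{theorem}\label{thm:A}
There are $p_0<1$ and $C$ with the following property. Let $A\ge2$, and let $q_1,q_2,q_3$ be real quadratic polynomials on $\R^4$ with coefficients bounded by $A$ and $q_j(0)=0$. Let $\mathbf w$ be the vector product of the $\nabla q_j(0)$, and suppose that $|q_j''(\mathbf w,\mathbf w)|\ge A^{-1}$ for each $j$. If $f_j$ is supported in $|\zeta|\le A^{-C}$ and $u_j(z)=\int e^{iz\cdot\zeta}f_j\,\delta(q_j)\,d\zeta$, then
\[
\big\||u_1||u_2||u_3|\big\|_{L^p(\R^4)}\le A^C\prod_j\|f_j\|_{L^2(\delta(q_j)d\zeta)},\qquad p_0\le p\le1 .
\]
The $f_j$ may take values in separable Hilbert spaces.
\end{theorem}

We use the theorem of Bennett--Carbery--Tao \cite[Theorem 1.16]{BCT}. Consider four bounded hypersurface patches in $\R^4$ with bounded $C^2$ norms, such that any four unit normals, one from each, have determinant bounded away from zero. Then their extension operators satisfy
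\begin{equation}\label{BCT}
\|u_1u_2u_3u_4\|_{L^{2/3}(B_R)}\ls_\epsilon R^\epsilon\prod_j\|f_j\|,
\end{equation}
with a constant depending only on these bounds. If the determinant is only $\gs K^{-1}$, \eqref{BCT} holds with a factor $K^C$. To see this, cut into caps of size $K^{-C}$, make a linear change of variables and dilate. Khintchine's inequality, with independent signs in each factor, extends \eqref{BCT} to Hilbert-valued data. For the same reason it suffices to prove Theorem \ref{thm:A} for scalar data.

\begin{proof}
Use $\nabla q_j(0)\cdot\zeta$ and $\mathbf w\cdot\zeta$ as coordinates. Then $q_j=\zeta_j+b_j\zeta_4^2+\cdots$ with $|b_j|\ge A^{-C}$. Replace $(\zeta_j,\zeta_4)$ by $(t^2b_j\zeta_j,t\zeta_4)$ with $t=A^{-C}$, and divide $q_j$ by $t^2b_j$. We may thus assume that $q_j$ is a small perturbation of $\zeta_j+\zeta_4^2$, and work in a small fixed ball. The estimates below are uniform over such $q_j$, and remain valid when the ball is enlarged by a fixed factor. Normalize $\|f_j\|=1$, so that $|u_j|\ls1$.

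\smallskip
\noindent\textbf{Step 1. Two consequences of \eqref{BCT}.} Let $\mathbf e$ be a unit vector close to the fourth axis, and $\pi$ the projection along $\mathbf e$ onto $\{z_4=0\}$. Take as fourth surface a piece of the hyperplane $\mathbf e^\perp$. Its extensions include the $\ell^2$-valued functions $(\alpha_i\phi(\pi z-i))_{i\in\mathbb Z^3}$, where $\phi$ is band limited and $|\phi|\ge1$ on the unit cube. Optimizing in $(\alpha_i)$ gives, for Hilbert-valued $u_j$,
\begin{equation}\label{A1}
\sum_{i}\Big(\int_{\mathcal C_i\cap B_R}\prod_{j\le3}|u_j|^{2/3}\Big)^{3/2}\ls R^\epsilon\prod_{j\le3}\|f_j\|,\qquad\mathcal C_i=\pi^{-1}(i+[0,1)^3).
\end{equation}

Let $1\ll K\ls R$. Cut the surfaces into caps $\tau$ of size $1/K$, and $B_R$ into cubes $Q$ of side $K$ with centres $z_Q$. Put
\[
c_{j,\tau}^2=\int|u_{j,\tau}|^2\w{(z-z_Q)/K}^{-10}dz,\qquad m_j(Q)^2=K^{-1}\sum_\tau c_{j,\tau}^2 .
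\]
The function $z\mapsto(u_{j,\tau}(z+y)\w{y/K}^{-5})_{\tau,y}$ is a Hilbert-valued extension with data of norm $\sim K^2$. On $Q$ its size is $\sim K^{1/2}m_j(Q)$. Apply \eqref{A1} with $\mathbf e$ the fourth axis. Each $Q$ contributes $\gs K^3\cdot K^{3/2}\cdot K^{3/2}\prod_jm_j(Q)$ to the left side, so
\begin{equation}\label{A2}
\sum_Q\prod_jm_j(Q)\ls R^\epsilon .
\end{equation}

Next suppose that one of the $f_j$, say $f_1$, is supported in a slab $|\zeta\cdot\mathbf e-b|\ls1/K$. We claim that
\begin{equation}\label{A3}
\int_Q|u_1u_2u_3|\ls K^{-1/4}\prod_j\|f_j\| .
\end{equation}
Let $Y_j(z)^2=\int|u_j(z+y)|^2\w{\pi y}^{-10}\w{y_4/K}^{-10}dy$. This is the squared norm of a Hilbert-valued extension with data of norm $\sim K^{1/2}\|f_j\|$. On the part of $\mathcal C_i$ within $O(K)$ of $Q$, the function $Y_j$ is comparable to a constant $Y_{j,i}$. So \eqref{A1} on a ball of radius $O(K)$ gives $\sum_i\prod_jY_{j,i}\ls K^\epsilon\prod_j\|f_j\|$, summed over the columns meeting $Q$. The slab condition gives $|u_1|\ls K^{-1/2}Y_1$. By Cauchy--Schwarz, $\int_{\mathcal C_i\cap Q}|u_1u_2u_3|\ls K^{-1/2}\prod_jY_{j,i}$. This proves \eqref{A3}.

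In \eqref{A3} one may replace $\|f_j\|$ by $m_j(Q)$, also when $u_j$ is replaced by a sum over some of its caps. Indeed, multiply $u_j$ by a bump $\psi_Q$ with $|\psi_Q|\ge1$ on $Q$ and spectrum in $|\zeta|\le1/K$. The product has $L^2$ norm $O(K^{1/2}m_j(Q))$. It is an integral of extensions from translates of the surface, over a parameter interval of length $O(1/K)$. Now use Minkowski's inequality and Cauchy--Schwarz.

\smallskip
\noindent\textbf{Step 2. A local estimate.} For each $Q$ choose $\tau_j^*$ maximizing $c_{j,\tau}$, and call the maximum $c_j^*$. Let $\mathbf n$ be a unit vector orthogonal to the three gradients $\nabla q_j$ at the centres of the $\tau_j^*$. Call a cap of the $j$th surface \emph{tangent} if $|\mathbf n\cdot\nabla q_j|\le C_3/K$ somewhere on it, with $C_3$ large. The function $\mathbf n\cdot\nabla q_j$ is affine, and its gradient $q_j''\mathbf n$ is close to $\pm(0,0,0,2)$. So the tangent caps lie in a slab as in \eqref{A3}.

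Call $Q$ \emph{narrow} if, for some $j$, all nontangent caps satisfy $c_{j,\tau}\le K^{-10}c_j^*$. The sum of these $O(K^3)$ caps is then $O(K^{-6}m_j(Q))$ on $Q$. By \eqref{A3} and Cauchy--Schwarz, $\int_Q|u_1u_2u_3|\ls K^{-1/4}\prod_jm_j(Q)$. By \eqref{A2}, the integral over all narrow cubes is $O(K^{-1/4}R^\epsilon)$.

If $Q$ is not narrow, take $j$ with the largest $c_j^*$ and a nontangent cap $\tau$ with $c_{j,\tau}>K^{-10}c_j^*$. Then
\[
\int_Q|u_1u_2u_3|^{8/9}\ls K^C(c_1^*c_2^*c_3^*)^{8/9}\ls K^C(c_1^*c_2^*c_3^*c_{j,\tau})^{2/3}.
\]
The normals of the four caps have determinant $\gs1/K$. Apply the Hilbert-valued form of \eqref{BCT} to each of the $O(K^C)$ such quadruples. It bounds the sum over these cubes by $K^CR^\epsilon$.

By Chebyshev's inequality,
\[
|\{z\in B_R:|u_1u_2u_3|>\beta\}|\ls R^\epsilon(K^C\beta^{-8/9}+K^{-1/4}\beta^{-1}).
\]
Choose $K$ comparable to a small power of $1/\beta$. We obtain $p_1\in(2/3,1)$ such that, for arbitrary data and $\beta\ge R^{-1}$,
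\begin{equation}\label{A4}
\Big|\Big\{z\in B_R:|u_1u_2u_3|>\beta\prod_j\|f_j\|\Big\}\Big|\ls R^\epsilon\beta^{-p_1}.
\end{equation}

\noindent\textbf{Step 3. Removal of $R^\epsilon$.} Let $\beta$ be small and $R=\beta^{-5}$. Let $\Omega\subset\{|u_1u_2u_3|>\beta\}$ have finite measure. At the cost of a constant factor in $|\Omega|$, assume that $\Omega=\bigcup\Omega_i$, with the $\Omega_i$ in $R$-separated cubes of side $R$.

Let $T$ be the $j$th extension operator, with a smooth cutoff, restricted to $\Omega$. Let $T_i$ be its restriction to $\Omega_i$. Because of the curvature in $\zeta_4$, the kernel of $TT^*$ is $O(|z-z'|^{-1/2})$. Hence
\[
TT^*\le\bigoplus_iT_iT_i^*+C|\Omega|R^{-1/2}.
\]
Recall Douglas' lemma: $TT^*\le SS^*$ implies that $T=SV$ for a contraction $V$. Applying it, we find that on $\Omega_i$
\[
u_j=T_if_{j,i}+e_j,\qquad\sum_i\|f_{j,i}\|^2\le1,\qquad\|e_j\|_{L^2(\Omega)}^2\ls|\Omega|R^{-1/2}.
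\]
By Chebyshev's inequality, $|e_1|+|e_2|+|e_3|\ll\beta$ on at least half of $\Omega$. There the product of the three localized extensions exceeds $\beta/2$. Since $3p_1>2$, \eqref{A4} gives
\[
|\Omega|\ls R^\epsilon\beta^{-p_1}\sum_i\prod_j\|f_{j,i}\|^{p_1}\ls\beta^{-p_1-5\epsilon}.
\]
As $u_1u_2u_3$ is bounded, the theorem follows for any $p_0\in(p_1,1)$.
\end{proof}

\end{document}
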